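\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{thmSN}{Theorem $\star$}
\newtheorem{thmIntro}{Theorem}
\newtheorem{corIntro}{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{defIntro}{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fe}{\mathfrak e}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Disc}{Disc}

\title{Finite generation of Noether--Lefschetz components by nodal liaison}
\author{Claude}
\date{Autonomous unpublished manuscript}

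\begin{document}

\begin{abstract}
We show that, outside a proper closed subset of $|\OO_{\PP^3}(d)|$, all components of the Noether--Lefschetz locus $NL(d)$ are obtained from finitely many of them by repeating one operation: let the surface acquire a node, twist its line bundle by a multiple of the exceptional curve, and smooth the node again. The generators have discriminant at most $d(d-1)^3/2$, which is less than six times that of linear determinantal surfaces. The proof rests on an exact formula for the mean square of the intersection numbers of a Hodge class with the vanishing cycles of its component.
\end{abstract}

\maketitle

\section*{Introduction}

\noindent
Arithmetically Cohen--Macaulay curves in $\PP^3$ form infinitely many families, and F. Gaeta showed that a single operation, liaison, produces all of them from complete intersections \cite{Ga}. Surfaces present a similar problem. For $d\ge4$, let $NL(d)\subset|\OO_{\PP^3}(d)|$ be the locus of smooth complex surfaces of degree $d$ with Picard rank at least two. It has infinitely many irreducible components, and we ask:

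\begin{question}\label{q1}
Is there a geometric procedure that produces the components of $NL(d)$ from finitely many of them?
\end{question}

\noindent
Theorem \ref{main} gives such a procedure for every component outside one proper closed subset. Let us first recall what is known. A component has codimension at most $\binom{d-1}{3}$. It is called \textit{general} if equality holds and \textit{special} otherwise.

\begin{thmSN}[\cite{CHM,BKU}]
The union of the general components of $NL(d)$ is dense in $|\OO_{\PP^3}(d)|$. The union of the special components is not Zariski dense.
\end{thmSN}

\noindent
For quartics, the Torelli theorem classifies the components by their lattices. For $d\ge5$ the period map is far from dominant, and explicit components have been found by choosing a convenient family of curves and counting the surfaces through them. This is the method of Ciliberto, Harris and Miranda \cite{CHM} and of Ciliberto and Lopez \cite{CL}. Leal, Lozano Huerta and Vite \cite{LLV} used it to show that determinantal surfaces fill components, and to compute their dimensions. These constructions do not describe an arbitrary component, whose curves may have very large degree.

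\medskip\noindent
We study a component through its plane sections and its singular members. Let $S=\CC[x,y,z,w]$. For $F\in S_d$ we write $X=\{F=0\}$ and $C=X\cap\{w=0\}$, and we let $H$ be the hyperplane class. We count forms rather than surfaces, so a general component has dimension $2d^2+2$.

\begin{defIntro}\label{def:free}
A \textit{marked component} is an irreducible component $\Sigma$ of the space of pairs $(F,L)$, where $X$ is smooth and $L$ is a line bundle on $X$ which is not a power of $\OO_X(1)$. Its \textit{discriminant} is $\Delta=(L\cdot H)^2-dL^2$. We say that $\Sigma$ is \textit{free} if, for general $(F,L)\in\Sigma$, the pair $(C,L|_C)$ is a general plane curve with a general line bundle of its degree.
\end{defIntro}

\noindent
We identify marked components that differ by a twist by $\OO(1)$. Every component of $NL(d)$ is the image of a marked component. A free component maps onto a general component of $NL(d)$ (Corollary \ref{cor:free}).

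\begin{defIntro}\label{def:wall}
A \textit{wall} is an irreducible family, of dimension $2d^2+1$, of pairs $(F,M)$ with the following properties: $X$ has one node and no other singularity, $M$ is a line bundle on the minimal resolution $Y$ of $X$, and $(C,M|_C)$ is general as above.
\end{defIntro}

\noindent
Let $R\subset Y$ be the exceptional curve. We will show that, for \textit{every} integer $j$, the pair $(Y,M(jR))$ deforms to smooth surfaces in $\PP^3$, and that these deformations sweep out a free component $\Sigma_j$ (Proposition \ref{prop:wall}). We say that the components $\Sigma_j$ of one wall are \textit{directly linked}. Our main result is the following.

\begin{thmIntro}\label{main}
Let $d\ge4$.
\begin{enumerate}[(i)]
\item There is a proper closed subset of $|\OO_{\PP^3}(d)|$ such that every component of $NL(d)$ not contained in it is the image of a free component.
\item Every free component is obtained, by a sequence of direct links which increase the discriminant, from one of the finitely many free components with discriminant at most $d(d-1)^3/2$. A component of discriminant $\Delta$ needs at most $\frac98(d-1)^3\log\Delta$ links.
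\end{enumerate}
\end{thmIntro}

\noindent
For $d\ge18$, a dimension count predicts that two general components are disjoint. Their closures behave very differently.

\begin{corIntro}\label{cor:intro}
The components of $NL(d)$ outside a proper closed subset fall into finitely many classes, such that any two components in one class are joined by a chain of general components in which consecutive closures meet in codimension one.
\end{corIntro}

\noindent
To lower the discriminant of a component one needs a wall on which $|L\cdot R|\ge2$. Our second result provides it. Let $J$ be the space of pairs $(C,L|_C)$. Let $\overline\Sigma\to J$ be the normal variety obtained from $\Sigma$ by allowing all degenerations of $X$ in which $C$ stays smooth; see Section \ref{sec:walls}.

\begin{thmIntro}\label{law}
Let $\Sigma$ be a free component of discriminant $\Delta$, and let $D_1,\dots,D_r$ be the prime divisors of $\overline\Sigma$ which consist of singular surfaces and dominate $J$. Then $r\geq1$ and each $D_i$ is a wall. Let $\pm k_i$ be the degree on $R$ of the limit of $L$ along $D_i$. Let $m_i>0$ be the share of $D_i$ in the degree of the discriminant hypersurface on a general fibre of $\overline\Sigma\to J$, so that $\sum m_i=1$. Then
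$$\sum_{i=1}^r m_i\,k_i^2=\frac{2\Delta}{d(d-1)^3}.$$
\end{thmIntro}

\noindent
The plan of degenerating to the boundary and inducting on a discriminant is modelled on the work of Harris on the Severi problem \cite{Ha}, and of Gieseker--Li and O'Grady on bundles over surfaces \cite{GL,OG}. The idea of detecting a Hodge class by nodes appears in \cite{Th}. Part (i) of Theorem \ref{main} uses the Ax--Schanuel theorem, as does the theorem of Baldi, Klingler and Ullmo quoted above. The main new step is Proposition \ref{key}, which shows that a general plane section controls the singularities of the surface.

\medskip\noindent
Our results have two limits. They say nothing about the components that are not free. These include the special components, which can be infinite in number \cite{Vo1}. They also do not decide when two sequences of links lead to the same component, so they do not count the components with a given lattice.

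\section*{Organization of the paper}

\noindent
Section 1 bounds the dimension of families of singular surfaces with general plane section. Section 2 studies walls and proves Theorem \ref{law}. Theorem \ref{main} is proved in Section 3. In Section 4 we locate the determinantal components among the generators.

\section{Surfaces with general plane section}

\noindent
Let $U\subset S_d$ be the set of forms with $X$ smooth, and let $B\subset S_d$ be the set of forms such that $F(x,y,z,0)$ is nonsingular. A surface in $B$ has only isolated singularities, all in the affine chart $w=1$. We let $J$ be the variety of pairs consisting of a nonsingular ternary form of degree $d$ and a line bundle of a fixed degree on its curve. It is smooth and irreducible. We will use the equalities
$$\dim J=d^2+2,\qquad \dim S_d-\dim S_{d-4}=2d^2+2,\qquad \dim S_{d-1}-\dim S_{d-3}=d^2.$$
A marked component is free exactly when it dominates $J$.

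\medskip\noindent
We recall some standard facts \cite[Ch.~5, 6]{Vo2}. A marked component is finite over $U$. Let $\lambda\neq0$ be the primitive part of $c_1(L)$, so that $\Delta=-d\lambda^2$, and let $\Omega$ generate $H^0(\omega_{\PP^3}(4))$. Near $(F,L)$, the space of pairs is defined by the equations $\langle\lambda,\Res A\Omega/F\rangle=0$ with $A\in S_{d-4}$. Hence every marked component has dimension at least $2d^2+2$. The spaces
\begin{equation}\label{eq:I}
I_j=\{A\in S_j:\ \langle\lambda,\Res AP\Omega/F^2\rangle=0\ \text{ for all }P\in S_{2d-4-j}\}
\end{equation}
form an ideal $I$, and $S/I$ is Artinian Gorenstein with socle in degree $2d-4$. The Zariski tangent space to the space of pairs is $I_d$.

\subsection{Adjoint ideals}
Let $f=0$ be an isolated surface singularity $(X,p)$ in $\CC^3$, and let $\pi:Y\to X$ be a resolution. Put $\omega_0=\Res(dx\,dy\,dz/f)$. The \textit{adjoint ideal} $\fa\subset\OO_{\CC^3,p}$ consists of the holomorphic germs $a$ such that $a\omega_0$ is holomorphic on $Y$.

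\medskip\noindent
For a continuous family of $2$-cycles $\gamma(u)$ in the Milnor fibres $\{f=u\}$, the integral
$$\mathcal I_a(u)=\int_{\gamma(u)}a\,\frac{dx\,dy\,dz}{df}$$
has an expansion in terms $u^\beta(\log u)^i$. We use the following theorem of Varchenko and Saito \cite{Va,Sa}: \textit{$a\in\fa$ if and only if, for every $\gamma$, only exponents $\beta>0$ occur.} In a holomorphic family with constant Milnor number, the coefficients of the expansion are holomorphic in the parameters \cite[Ch.~12]{AGV}.

\medskip\noindent
In the next two lemmas, $f_t=0$ is a family of such singularities over a smooth germ. We assume that it has constant Milnor number, a simultaneous resolution, and a flat family of adjoint ideals $\fa_t$. A dot denotes the derivative at $t=0$ along a tangent vector, and $\fe$ is the ideal generated by all the derivatives $\dot f$.

\begin{lem}\label{lem:D}
There is a linear map $\theta:\fe\fa\to\OO_{\CC^3,p}/\fa$ such that $\theta(\dot f a_0)=\dot a$ for every tangent vector and every holomorphic family $a_t\in\fa_t$.
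\end{lem}
\begin{proof}
By flatness, every element of $\fe\fa$ is a sum of such products $\dot fa_0$. So we must show that if a sum of them vanishes, then the sum $b$ of the corresponding germs $\dot a$ lies in $\fa$. The derivative of $\mathcal I_{a_t}$ along the tangent vector is
$$\mathcal I_{\dot a}-\frac{d}{du}\mathcal I_{\dot fa_0}.$$
It has only positive exponents, because this is true of $\mathcal I_{a_t}$ for all $t$. When we add these expressions the second terms cancel. Thus $\mathcal I_b$ has only positive exponents, and $b\in\fa$.
\end{proof}

\begin{lem}\label{lem:c}
There is an ideal $\fc$ of finite colength with $\fe\subset\fc\subsetneq\fa$. If $p$ is not a node, it can be chosen so that $\fa/\fc$ has length at least $2$.
\end{lem}
\begin{proof}
If $p$ has type $A_1$ or $A_2$, then $\fa$ is the unit ideal and the family is locally trivial. We take $\fc=(f,f_x,f_y,f_z)$, which has colength $1$ or $2$ respectively.

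In every other case there is a line through $p$ which lies in the kernel of the quadratic part of $f$, and on which the cubic part vanishes. Take $p$ as the origin and this line as the $z$-axis. Put $\fb=(x,y,z^4)$, and blow up $Y$ until $\fb\OO_Y=\OO_Y(-Z)$ is invertible. Let $\fc$ consist of the germs $a$ such that $a\omega_0$ is a section of $\omega_Y(-Z)$.

Differentiating $f_t=0$ on the simultaneous resolution gives $\dot f+v_1f_x+v_2f_y+v_3f_z=0$ locally on $Y$, with $v_i$ holomorphic. Hence $\dot f\omega_0$ is locally a combination of $dy\wedge dz$, $dx\wedge dz$ and $dx\wedge dy$. Along an exceptional curve with valuation $\nu$, the form $dx\wedge dz$ vanishes to order at least $\nu(x)+\nu(z)-1\ge\nu(\fb)$, and likewise for the other two. Therefore $\fe\subset\fc$.

Let $h$ be a general linear combination of $x,y,z^4$, and let $\Gamma=\{f=h=0\}$. The divisor of $h$ on $Y$ is $Z+\widetilde\Gamma$, where $\widetilde\Gamma$ is the normalization of $\Gamma$. Push forward the sequence
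$$0\to\omega_Y\to\omega_Y(\widetilde\Gamma)\to\omega_{\widetilde\Gamma}\to0,$$
use $R^1\pi_*\omega_Y=0$, and multiply by $h$. Viewing our ideals in $\OO_X$, we find that $\fc$ maps onto the conductor of $\Gamma$ with kernel $h\fa$. Hence the length of $\fa/\fc$ is the colength of the conductor, which is the $\delta$-invariant of $\Gamma$. In the coordinates $x,z$ on the smooth surface $h=0$, the equation of $\Gamma$ lies in $(x,z^2)^2$. So $\Gamma$ is singular and is neither a node nor an ordinary cusp, which gives $\delta\ge2$.
\end{proof}

\subsection{A dimension bound}

\begin{prop}\label{key}
Let $T$ be an irreducible variety parametrizing forms $F_t\in B$, resolutions $Y_t\to X_t$ which are isomorphisms over the smooth locus, and line bundles $M_t$ on $Y_t$. Suppose that $T\to J$ is dominant and that $T\to B\times J$ is generically finite onto its image. Let $t\in T$ be general.
\begin{enumerate}[(a)]
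\item If $X_t$ is smooth, then $I_{d-3}=0$.
\item If $X_t$ is singular, then $\dim T\le2d^2+1$. If equality holds, then $X_t$ has one node and no other singularity.
\item Suppose $X_t$ has one node and no other singularity. Then the $\binom{d-1}3$ equations which keep $c_1(M_t)$ of type $(1,1)$ have independent differentials on the hypersurface of nodal forms.
\end{enumerate}
Part (c) also holds at any point of a smooth analytic family of one-nodal pairs where the map to $J$ is a submersion.
\end{prop}
\begin{proof}
After shrinking $T$ we may assume that it is smooth, that $T\to J$ is a submersion, and that $T\to B\times J$ is an immersion. We may also assume that the $Y_t$ and their exceptional curves form locally topologically trivial families, and that the two lemmas apply at each singular point. For one-nodal surfaces with their minimal resolutions the last two conditions are automatic, and (c) will not use the immersion. We work near one point of $T$ and drop the index $t$ there.

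Let $\fa_j$ and $\fe_j$ be the spaces of forms of degree $j$ whose germs lie in $\fa$ and $\fe$ at every singular point. If $X$ is smooth, both equal $S_j$. Since $w$ is a unit at the singular points, a form $wP$ lies in one of these ideals only if $P$ does. The adjoint ideals define an ideal sheaf on $\PP^3$, and Kawamata--Viehweg vanishing gives
$$H^1(\PP^3,\fa(j))=H^1(Y,\omega_Y(j-d+4))=0\qquad\text{for } j\ge d-3.$$
Therefore $\fa(d-2)$ is $0$-regular, hence globally generated, and
\begin{equation}\label{eq:d2}
\dim\fa_{d-1}-\dim\fa_{d-3}=d^2.
\end{equation}

\smallskip\noindent\textit{Step 1: a pairing.}
Replace $M_t$ by a positive power, twisted by $H$ and by exceptional curves, so that it has degree zero on $C$ and on every exceptional curve. This changes the map to $J$ by an \'etale map, and it multiplies the equations in (c) by a constant.

Choose a logarithm $\eta_t\in H^1(\OO_{C_t})$ of $M_t|_{C_t}$. By the exponential sequences of $Y$ and $C$, it determines a lift of $c_1(M)$ to $H^2(Y,C;\ZZ)=H_2(Y\setminus C,\ZZ)$, whose image in $H^2(\OO_Y(-C))$ is, up to sign, the coboundary of $\eta$. The lift is orthogonal to the exceptional curves, so it is represented by a cycle in the smooth locus of $X\setminus C$. Let $\tau$ be a small tube around this cycle in $\PP^3\setminus\{wF=0\}$. Serre duality gives, for nearby $t$ and a constant $\kappa\ne0$,
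\begin{equation}\label{eq:AJ}
\int_\tau\frac{A_t\Omega}{wF_t}=\kappa\,\langle\eta_t,A_t|_{C_t}\rangle\qquad\text{for }A_t\in(\fa_t)_{d-3}.
\end{equation}
Here we use $\omega_C=\OO_C(d-3)$. Taking $A_t$ divisible by $w$, we get
\begin{equation}\label{eq:Hodge}
\int_\tau\frac{A_t\Omega}{F_t}=0\qquad\text{for }A_t\in(\fa_t)_{d-4}.
\end{equation}
So the functional $A\mapsto\int_\tau A\Omega/F$ on $S_{d-4}$ is induced by a linear functional $\varphi$ on $\bigoplus_p\OO_p/\fa$. Using Lemma \ref{lem:D} at each singular point, define
$$\psi(P)=\varphi(\theta P)-\int_\tau\frac{P\Omega}{F^2}$$
for the forms $P$ of degree $2d-4$ whose germs lie in $\fe\fa$.

Let $G=\dot F\in\fe_d$ come from a tangent vector of $T$. Differentiating \eqref{eq:Hodge} gives
\begin{equation}\label{eq:one}
\psi(GA)=0\qquad\text{for }A\in\fa_{d-4}.
\end{equation}
Suppose next that we move along a curve in $T$ on which $F(x,y,z,0)$ is constant, so that $G=wG'$. The image of $(\fa_t)_{d-3}$ in $H^0(\omega_C)$ is the annihilator of $H^1(\OO_{Y_t})$. The latter is the tangent space to an abelian subvariety of the Jacobian of $C$, so it does not move. Hence any $A\in\fa_{d-3}$ extends to a family $A_t$ with constant restriction to $C$. Then $\dot A$ is divisible by $w$, and differentiating \eqref{eq:AJ} gives
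\begin{equation}\label{eq:two}
\psi(G'A)=\kappa\,\langle\dot\eta,A|_C\rangle\qquad\text{for }A\in\fa_{d-3}.
\end{equation}

\smallskip\noindent\textit{Step 2: nondegeneracy.}
Put $K_j=\{A\in\fa_j:\psi(\fe_{2d-4-j}\,A)=0\}$. Clearly $S_1K_{d-4}\subset K_{d-3}$.

Let $A\in K_{d-3}$. Since $T\to J$ is a submersion, $\dot\eta$ takes every value in \eqref{eq:two}. Thus $A|_C=0$, and $A=wA'$ with $A'\in\fa_{d-4}$. The form $A'$ pairs to zero with $w\fe_{d-1}$ by assumption, and with every $G$ by \eqref{eq:one}. The forms $G$ restrict to all ternary forms of degree $d$, so together with $w\fe_{d-1}$ they span $\fe_d$. Hence $A'\in K_{d-4}$, and we have shown that
$$S_1K_{d-4}\subset K_{d-3}\subset wK_{d-4}.$$
If $K_{d-4}\ne0$, multiplying by $x$ an element with the least order of vanishing along $w=0$ contradicts these inclusions. Therefore
$$K_{d-4}=0\qquad\text{and}\qquad K_{d-3}=0.$$

If $X$ is smooth, then $K_{d-3}=I_{d-3}$, which proves (a). If $X$ has one node $p$, then $\fa$ is the unit ideal and $\psi(P)=-\int_\tau P\Omega/F^2$. The forms in $\fe_d$ vanish at $p$, so they are tangent to the hypersurface of nodal forms. Thus $K_{d-4}=0$ implies (c).

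\smallskip\noindent\textit{Step 3: the count.}
By \eqref{eq:two}, the tangent space to the fibre of $T\to J$ embeds in the kernel of $\fe_{d-1}\to\fa_{d-3}^\vee$. This map is onto by Step 2. With \eqref{eq:d2} we obtain
$$\dim T\le(d^2+2)+d^2-\dim(\fa_{d-1}/\fe_{d-1}).$$
Since $\fa(d-2)$ is globally generated and $\OO(1)$ is very ample, $\fa_{d-1}$ maps onto every quotient sheaf of $\fa$ of length at most $2$. By Lemma \ref{lem:c}, the last dimension is therefore at least $1$ if $X$ is singular. It is at least $2$ if $X$ has two singular points, or a singular point which is not a node. This proves (b).
\end{proof}

\begin{cor}\label{cor:free}
A marked component $\Sigma$ is free if and only if $I_{d-3}=0$ at its general point. In that case it is generically smooth of dimension $2d^2+2$, its very general surface has Picard rank $2$, and its image is a general component of $NL(d)$.
\end{cor}
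\begin{proof}
One implication is Proposition \ref{key}(a). Suppose $I_{d-3}=0$. Then $I_{d-4}=0$, and Gorenstein duality gives $\dim I_d=2d^2+2$ and $\dim I_{d-1}=d^2$. So $\Sigma$ is smooth of dimension $2d^2+2$ at this point. Formula \eqref{eq:two}, whose proof for smooth surfaces does not use dominance, shows that the tangent space to the fibre of $\Sigma\to J$ lies in $wI_{d-1}$. Hence $\Sigma$ dominates $J$.

Consider the minimal free resolution
$$0\to S(-2d)\to E_3\to E_2\to E_1\to S$$
of $S/I$. The generators of $E_1$ have degree at least $d-2$, so those of $E_3$ have degree at least $d$. Since $E_3\cong E_1^\vee(-2d)$, the ideal $I$ is generated in degrees at most $d$.

At a very general point of $\Sigma$, any primitive rational Hodge class $\lambda'$ stays of type $(1,1)$ along $\Sigma$. So $I_d(\lambda)\subset I_d(\lambda')$, and then $I_{2d-4}(\lambda)\subset I_{2d-4}(\lambda')$. This means that $\lambda'$ is proportional to $\lambda$. The last two assertions follow.
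\end{proof}

\begin{remark}\label{rem:exists}
Free components exist. A general line bundle of degree $\binom d2$ on a smooth plane curve of degree $d$ is the cokernel of a $d\times d$ matrix of linear forms \cite[\S3]{Be}. A general such matrix on $\PP^3$ defines a smooth surface \cite[Prop.~1.1]{LLV}. So linear determinantal surfaces dominate $J$.
\end{remark}

\section{Walls and the proof of Theorem \ref{law}}\label{sec:walls}

\subsection{The components through a wall}
Let $F_0\in B$ define a surface with one node and no other singularity. For $F$ near $F_0$, let $u(F)$ be the critical value of $F(x,y,z,1)$ near the node. It is a local equation for the smooth hypersurface of nodal forms. Over the double cover $\widetilde B=\{s^2=u\}$ the surfaces have a simultaneous resolution \cite{At}, with central fibre $Y$. For $\ell\in H^2(Y,\ZZ)$ of type $(1,1)$, let $\widetilde B_\ell\subset\widetilde B$ be the germ on which $\ell$ stays of type $(1,1)$. The resolved family over $\widetilde B_\ell$ carries a line bundle of class $\ell$.

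\begin{prop}\label{prop:wall}
Suppose that $(F_0,M)$ lies in a smooth family of one-nodal pairs whose map to $J$ is a submersion at this point. Put $k=M\cdot R$ and $\ell_j=c_1(M)+j[R]$. For every $j\in\ZZ$, the germ $\widetilde B_{\ell_j}$ is smooth of dimension $2d^2+2$ and transverse to $\{s=0\}$. Its part with $s\neq0$ maps onto an open subset of a free component $\Sigma_j$, and
\begin{equation}\label{eq:jump}
\Delta(\Sigma_j)=\Delta(\Sigma_0)+2d\,j(j-k).
\end{equation}
Its part with $s=0$ does not depend on $j$, and is a germ of a wall.
\end{prop}
\begin{proof}
Along $s=0$ the class of $R$ is algebraic, so there the equations of $\widetilde B_{\ell_j}$ do not depend on $j$. Their differentials on $\{s=0\}$ are independent by Proposition \ref{key}(c). This gives smoothness, transversality and the dimension. The map $\widetilde B_{\ell_j}\to J$ is a submersion because its restriction to the given nodal family is one. Hence $\Sigma_j$ is free, and the part with $s=0$ dominates $J$. Formula \eqref{eq:jump} follows from $R^2=-2$ and $R\cdot H=0$.
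\end{proof}

\subsection{The boundary of a free component}
Let $\Sigma$ be free, and discard the pairs with $F\notin B$. Take the closure of the image of $\Sigma$ in $B\times J$, and let $\overline\Sigma$ be its normalization in the function field of $\Sigma$. Over $U$ this is the normalization of $\Sigma$. We write $\Disc$ for the discriminant of quaternary forms of degree $d$.

\begin{prop}\label{prop:boundary}
Let $D\subset\overline\Sigma$ be a prime divisor which consists of singular surfaces and dominates $J$. Its general surface has one node and no other singularity. Moreover, $\Sigma$ is the component $\Sigma_0$ of Proposition \ref{prop:wall} for a line bundle $M$ on the resolution of this surface. The function $\Disc$ vanishes along $D$ to order $1$ if $k=M\cdot R$ is zero, and to order $2$ otherwise.
\end{prop}
\begin{proof}
Pass to a finite extension of the valuation ring of $D$, so that $L$ is defined on the generic fibre. It extends to a line bundle on the smooth locus of the family, which is a regular scheme. Restrict this bundle to the closed fibre, extend it to a resolution, and spread out. We obtain a family as in Proposition \ref{key} over a generically finite cover of $D$, and its map to $J$ is induced by that of $D$. Since $\dim D=2d^2+1$, part (b) gives the first assertion.

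Let $q\in D$ be general. A double cover of the germ $(\overline\Sigma,q)$ branched along $D$ maps to $\widetilde B$. There $c_1(L)$ becomes a constant class $\ell\in H^2(Y,\ZZ)$, so the cover maps to $\widetilde B_\ell$. By continuity, the line bundles of class $\ell$ along $D$ induce the given map $D\to J$, which is a submersion at $q$. So Proposition \ref{prop:wall} applies with $c_1(M)=\ell$. The map from the cover to $\widetilde B_\ell$ is finite, and it is onto by dimension. Hence $\Sigma=\Sigma_0$.

The classes that $\ell$ defines on one surface at $(F,s)$ and at $(F,-s)$ differ by the reflection in the vanishing cycle. If $k\ne0$ they are distinct, so $\widetilde B_\ell\setminus\{s=0\}\to\Sigma$ is injective. It extends to a finite bimeromorphic map of normal germs $\widetilde B_\ell\to(\overline\Sigma,q)$, which is an isomorphism. Thus $u=s^2$ vanishes to order $2$. If $k=0$ the two classes agree. Then $\widetilde B_\ell$ is invariant under $s\mapsto-s$, and the same argument identifies $(\overline\Sigma,q)$ with the quotient, on which $u$ is a coordinate. Finally, $\Disc$ is $u$ times a unit.
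\end{proof}

\subsection{The mean square}

\begin{proof}[Proof of Theorem \ref{law}]
By Proposition \ref{prop:boundary}, each $D_i$ is a wall. We will compute on a complete curve that meets only these degenerations.

\smallskip\noindent\textit{Step 1: a complete family.}
Let $K$ be a connected component of a general fibre of $\overline\Sigma\to J$. It is normal of dimension $d^2$, and it is finite over the affine space of forms
$$F=F_d+wF_{d-1}+\dots+w^dF_0,\qquad F_i\in\CC[x,y,z]_i,$$
with $F_d$ fixed. The translations of the chart $w=1$ and the scalings of $w$ act on $K$. The scalings have positive weights on this affine space. So $K$ is a cone, and its quotient $\PP(K)$ is a normal projective variety.

A point with nontrivial stabilizer in $\CC^*$ has $F_{d-1}=0$. A nonzero translation adds to $F_{d-1}$ a nonzero directional derivative of $F_d$. Hence such points form a set of codimension at least $3$. The other points of $K$ over singular surfaces are, outside a set of codimension $2$, general points of the $D_i$ in the sense of Proposition \ref{prop:boundary}.

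Let $T\subset\PP(K)$ be a general complete intersection curve for a very ample multiple of the tautological class. It is smooth, it avoids these two sets, and it meets the $D_i$ transversally. Over $T$ the cone is a principal $\CC^*$-bundle. It gives a line bundle $\mathcal A$ of degree $\alpha>0$ such that the coefficients of $F_{d-i}$ are sections of $\mathcal A^i$. We obtain a $\PP^3$-bundle $\mathcal P\to T$ and a hypersurface $\mathcal X\subset\mathcal P$. Here $x,y,z$ are sections of $\OO_{\mathcal P}(1)$, and $w$ is a section of $\OO_{\mathcal P}(1)\otimes\mathcal A^{-1}$. If $\xi=c_1(\OO_{\mathcal P}(1))$ and $h$ is the class of a fibre, then
$$[\mathcal X]=d\xi,\qquad[w=0]=\xi-\alpha h,\qquad\mathcal X\cap\{w=0\}=C\times T.$$

For each singular fibre, over $q\in T$, let $k_q$ and $e_q\in\{1,2\}$ be the degree and the order of vanishing in Proposition \ref{prop:boundary}. The invariant $\Disc$ has weight $d(d-1)^3$ under $GL_4$, so
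\begin{equation}\label{eq:count}
\sum_qe_q=d(d-1)^3\alpha.
\end{equation}
In particular $r\ge1$.

\smallskip\noindent\textit{Step 2: a self-intersection.}
If $k_q=0$, then $\mathcal X$ is smooth along the fibre. If $k_q\ne0$, it has one ordinary double point there. Blow up $\mathcal P$ at these double points, with exceptional divisors $E_q$. The strict transform $i:\mathcal X'\hookrightarrow\mathcal P'$ is smooth, it has class $d\xi-2\sum E_q$, and it meets $E_q$ in a smooth quadric $Q_q$.

The Brauer group of $\CC(T)$ is trivial, so $L$ is defined on the generic fibre. It extends to a line bundle $\mathcal L$ on $\mathcal X'$. Let $(a_q,b_q)$ be its bidegree on $Q_q$. Contracting one ruling of $Q_q$ gives the simultaneous resolution, and $\OO(Q_q)$ has bidegree $(-1,-1)$ on $Q_q$. Hence $k_q=\pm(a_q-b_q)$.

Put $\Lambda=c_1(\mathcal L)-\frac{L\cdot H}{d}\,\xi$. The bundle $L|_C$ is constant along $T$, so $\Lambda$ restricts to a multiple of $h$ on $C\times T$. Thus $\Lambda^2(\xi-\alpha h)=0$, and
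$$\Lambda^2\cdot d\xi=d\alpha\,\Lambda^2h=-\alpha\Delta.$$
The classes $\xi^2$, $\xi h$ and $E_q^2$ form a basis of $H^4(\mathcal P',\mathbb Q)$. We have $i_*\Lambda\cdot\xi h=0$, $\ i_*\Lambda\cdot E_q^2=-(a_q+b_q)$ and $E_q^4=-1$. So, for some number $c$,
$$i_*\Lambda=c\,\xi h+\sum_q(a_q+b_q)E_q^2,\qquad (i_*\Lambda)^2=-\sum_q(a_q+b_q)^2.$$
On the other hand, the self-intersection formula gives
$$(i_*\Lambda)^2=\Lambda^2\cdot\Big(d\xi-2\sum_qQ_q\Big)=-\alpha\Delta-4\sum_qa_qb_q.$$
Comparing the two expressions, we find
\begin{equation}\label{eq:squares}
\sum_qk_q^2=\alpha\Delta.
\end{equation}
Since $e_q=2$ whenever $k_q\neq0$, this says $\sum e_qk_q^2=2\alpha\Delta$. Add these identities over the components $K$ of the fibre, using the same multiple of the tautological class on each, and divide by the sum of the identities \eqref{eq:count}. The share of $D_i$ in $\sum e_q$ is $m_i$, and the formula follows.
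\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{proof}[Proof of part (ii)]
Let $\Sigma$ be free with $\Delta>d(d-1)^3/2$. By Theorem \ref{law} it has a wall with
$$k^2\ge\frac{2\Delta}{d(d-1)^3}>1.$$
Take $j=\lfloor k/2\rfloor$ in Proposition \ref{prop:wall}. The directly linked component $\Sigma_j$ is free, and \eqref{eq:jump} gives
$$\Delta(\Sigma_j)=\Delta-2d\left\lfloor\frac{k^2}4\right\rfloor\le\Delta-\frac49dk^2\le\Big(1-\frac{8}{9(d-1)^3}\Big)\Delta.$$
Discriminants are positive integers. So after at most $\frac98(d-1)^3\log\Delta$ steps we reach a free component with discriminant at most $d(d-1)^3/2$.

For such a component, twist $L$ so that its degree $e=L\cdot H$ satisfies $\frac32d^2-d\le e<\frac32d^2$. Then $h^2(L)=0$ and
\begin{equation}\label{eq:RR}
\chi(L)=\chi(\OO_X)+\frac{e(e-d(d-4))-\Delta}{2d}
\end{equation}
is positive. Hence $L$ is the class of a curve whose degree and arithmetic genus take finitely many values. The corresponding Hilbert schemes are of finite type, so there are finitely many such components.
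\end{proof}

\noindent
For part (i), let $\mathcal H\to U$ be the algebraic flat bundle of primitive cohomology. Let $V$ be its fibre at a base point and put $b=\dim V\geq21$. The monodromy group is Zariski dense in $O(V)$ \cite[Th.~4.4.1]{De}. Let $\mathcal G\to U$ be the bundle of isometries $V\to\mathcal H_F$, and let $\mathcal S\subset\mathcal G$ be the leaf given by parallel transport. We use the Ax--Schanuel theorem in the following form.

\begin{theorem}[{\cite[Th.~1.1]{BT}, \cite[Th.~A]{BCFN}}]\label{AS}
Let $W\subset\mathcal G$ be a closed algebraic subset, and let $\Gamma\subset W\cap\mathcal S$ be an irreducible analytic germ with
$$\dim W<\dim\Gamma+\dim O(V).$$
Then the connected algebraic monodromy group of the Zariski closure of the image of $\Gamma$ in $U$ is a proper subgroup of $SO(V)$.
\end{theorem}

\begin{proof}[Proof of part (i)]
The total space of the Hodge subbundle $\mathcal F^1\subset\mathcal H$ is irreducible of dimension $2d^2+2+b$. Formula \eqref{eq:I} makes sense for any vector $v\in\mathcal F^1_F$ in place of $\lambda$. The pairs $(F,v)$ with $I_{d-3}\ne0$ form a closed algebraic subset $\mathcal D\subset\mathcal F^1$, which is stable under scaling $v$. It is a proper subset by Remark \ref{rem:exists} and Corollary \ref{cor:free}. The same corollary shows that every marked component which is not free maps into $\mathcal D$ under $(F,L)\mapsto(F,\lambda)$.

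Suppose that the images of these components are Zariski dense in $U$. Then some irreducible component $\mathcal Z$ of the Zariski closure of their union in $\mathcal D$ dominates $U$, and the marked components contained in $\mathcal Z$ are dense in it. Locally, the flat trivialization defines a holomorphic map $\mathcal Z\to V$. Its differential is given by the connection, so it has maximal rank on a Zariski open subset $\mathcal Z^\circ$ of the smooth locus. Some marked component meets $\mathcal Z^\circ$, and the map is locally constant along that component. Hence all its fibres in $\mathcal Z^\circ$ have dimension at least $2d^2+2$.

The condition $v^2\neq0$ holds on the marked components, hence on a dense open subset of $\mathcal Z$. Choose $(F,v)\in\mathcal Z^\circ$ with $v^2\neq0$ and $F$ very general, and use $F$ as the base point. Put
$$W=\{g\in\mathcal G: g(v)\in\mathcal D\}.$$
The map $g\mapsto g(v)$ sends $\mathcal G$ onto the vectors of square $v^2$, with fibres of dimension $\dim O(V)-(b-1)$. Since $\mathcal D$ is a proper subset of $\mathcal F^1$ which is stable under scaling, its vectors of square $v^2$ form a set of dimension at most $2d^2+b$. Therefore
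$$\dim W\le2d^2+1+\dim O(V).$$
The fibre of $\mathcal Z^\circ\to V$ through $(F,v)$ gives a germ $\Gamma\subset W\cap\mathcal S$ of dimension at least $2d^2+2$. Let $U'$ be the Zariski closure of its image in $U$. By Theorem \ref{AS}, the connected algebraic monodromy group of $U'$ is a proper subgroup of $SO(V)$.

Since $U'$ contains the very general point $F$, it has the same generic Mumford--Tate group as $U$. Its connected algebraic monodromy group is then normal in $SO(V)$ \cite[Th.~1]{An}, so it is trivial. By the theorem of the fixed part, the period map is constant on $U'$. Infinitesimal Torelli now gives $\dim U'\le\dim GL_4=16$, which contradicts $\dim U'\ge2d^2+2$.

So the marked components which are not free lie over a proper closed subset of $U$, which may be taken stable under scaling. This proves (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:intro}]
Sort the free components according to a generator from which they are obtained. The closures of the images of two directly linked components both contain the surfaces of their common wall, and these have codimension one in each.
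\end{proof}

\section{Determinantal components}

\noindent
We finish by showing that the free components of least discriminant are among the determinantal components of \cite{LLV}. In particular, the bound for the generators in Theorem \ref{main} has the right order of growth in $d$.

\begin{prop}\label{prop:det}
Let $(F,L)$ be a general point of a free component, twisted so that $t=\chi(L|_C)$ satisfies $1\le t\le d$. Then
$$\Delta=\frac{d^2(d^2-1)}{12}-t(d-t)+2d\,h^1(L(-1)).$$
The last term vanishes if and only if $L$ is the cokernel of a square matrix of linear and quadratic forms with determinant $F$.
\end{prop}
\begin{proof}
Since $L|_C$ is general, $h^0(L|_C(j))=0$ for $j<0$ and $h^1(L|_C(j))=0$ for $j\ge0$. The restriction sequences give $h^0(L(-1))=h^2(L(-1))=0$. The formula follows from \eqref{eq:RR} applied to $L(-1)$, whose degree is $t+d(d-5)/2$.

The same sequences show that $H^1(L(j-1))\to H^1(L(j))$ is injective for $j<0$ and surjective for $j\ge0$. So $h^1(L(-1))=0$ if and only if $L$ is arithmetically Cohen--Macaulay. In that case $L$ is the cokernel of a square matrix with the same graded Betti numbers as the general line bundle $L|_C$, and its entries have degrees $1$ and $2$ \cite[\S\S1, 3]{Be}. The converse is clear.
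\end{proof}

\begin{remark}
For $d=4$ the minimal values are $20$, $17$ and $16$. They belong to the divisors $\mathcal F_1,\mathcal F_2,\mathcal F_3$ of \cite[\S4]{LLV}. The quartics containing a line or a conic have discriminants $9$ and $12$, so these two components are not free.
\end{remark}

\begin{remark}
The proof of \eqref{eq:squares} applies to a pencil of hyperplane sections of a general linear determinantal threefold in $\PP^4$. There $\alpha=1$, and $k_q=\pm1$ at each node of the threefold. The identity then gives $d^2(d^2-1)/12$ nodes, in agreement with the Giambelli--Porteous formula.
\end{remark}

\noindent
Our descent stops at discriminant $d(d-1)^3/2$, because below this value the mean square in Theorem \ref{law} is at most $1$. We do not know whether it can be continued. A positive answer to the following question would complete the analogy with Gaeta's theorem.

\begin{question}
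Is every free component obtained by direct links from a determinantal one?
\end{question}

\begin{thebibliography}{BCFN}

\bibitem[An]{An} Y. Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).

\bibitem[AGV]{AGV} V. I. Arnold, S. M. Gusein-Zade and A. N. Varchenko, \emph{Singularities of differentiable maps II}, Birkh\"auser, 1988.

\bibitem[At]{At} M. F. Atiyah, \emph{On analytic surfaces with double points}, Proc. Roy. Soc. London Ser. A 247 (1958).

\bibitem[BT]{BT} B. Bakker and J. Tsimerman, \emph{Functional transcendence of periods and the geometric Andr\'e--Grothendieck period conjecture}, arXiv:2208.05182.

\bibitem[BKU]{BKU} G. Baldi, B. Klingler and E. Ullmo, \emph{Non-density of the exceptional components of the Noether--Lefschetz locus}, Int. Math. Res. Not. (2024).

\bibitem[Be]{Be} A. Beauville, \emph{Determinantal hypersurfaces}, Michigan Math. J. 48 (2000).

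\bibitem[BCFN]{BCFN} D. Bl\'azquez-Sanz, G. Casale, J. Freitag and J. Nagloo, \emph{A differential approach to Ax--Schanuel, I}, arXiv:2102.03384.

\bibitem[CHM]{CHM} C. Ciliberto, J. Harris and R. Miranda, \emph{General components of the Noether--Lefschetz locus and their density in the space of all surfaces}, Math. Ann. 282 (1988).

\bibitem[CL]{CL} C. Ciliberto and A. F. Lopez, \emph{On the existence of components of the Noether--Lefschetz locus with given codimension}, Manuscripta Math. 73 (1991).

\bibitem[De]{De} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

\bibitem[Ga]{Ga} F. Gaeta, \emph{Sulle curve sghembe algebriche di residuale finito}, Ann. Mat. Pura Appl. 27 (1948).

\bibitem[GL]{GL} D. Gieseker and J. Li, \emph{Irreducibility of moduli of rank-2 vector bundles on algebraic surfaces}, J. Differential Geom. 40 (1994).

\bibitem[Ha]{Ha} J. Harris, \emph{On the Severi problem}, Invent. Math. 84 (1986).

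\bibitem[LLV]{LLV} M. Leal, C. Lozano Huerta and M. Vite, \emph{The Noether--Lefschetz locus of surfaces in $\PP^3$ formed by determinantal surfaces}, arXiv:2303.09028.

\bibitem[OG]{OG} K. O'Grady, \emph{Moduli of vector bundles on projective surfaces: some basic results}, Invent. Math. 123 (1996).

\bibitem[Sa]{Sa} M. Saito, \emph{On the exponents and the geometric genus of an isolated hypersurface singularity}, Proc. Sympos. Pure Math. 40, Part 2 (1983).

\bibitem[Th]{Th} R. P. Thomas, \emph{Nodes and the Hodge conjecture}, J. Algebraic Geom. 14 (2005).

\bibitem[Va]{Va} A. N. Varchenko, \emph{Asymptotic Hodge structure in the vanishing cohomology}, Math. USSR Izv. 18 (1982).

\bibitem[Vo1]{Vo1} C. Voisin, \emph{Contrexemple \`a une conjecture de J. Harris}, C. R. Acad. Sci. Paris 313 (1991).

\bibitem[Vo2]{Vo2} C. Voisin, \emph{Hodge theory and complex algebraic geometry II}, Cambridge University Press, 2003.

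\end{thebibliography}

\end{document}
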